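\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\usepackage[hidelinks]{hyperref}
\titleformat{\section}{\normalfont\scshape\centering}{\thesection}{0.7em}{}
\titleformat{\subsection}[runin]{\normalfont\slshape}{\thesubsection}{0.5em}{}[.]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thmmain}}
\newtheorem*{thmB}{Theorem~\ref{thmdiag}}
\newtheorem*{thmC}{Theorem~\ref{thmtriplet}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Bl}{\mathfrak{B}}
\newcommand{\E}{\mathbb{E}}
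\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\colim}{\operatorname{colim}}

\begin{document}

\begin{center}
\textbf{\large Full Logarithmic Conformal Field Theories in All Genera\\[0.5ex] without Singularities and Beyond Rigidity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $V$ be any $\mathbb{N}$-graded $C_2$-cofinite vertex operator algebra. We prove that every boundary theory for $V$, in particular every symmetric Frobenius algebra in its module category, extends to an open-closed conformal field theory on Riemann surfaces of arbitrary genus. The bulk two-point function is non-degenerate, sewing along circles creates no punctures, and the extension is unique among those whose bulk fields are detected on the disk. Neither rationality, rigidity, self-contragredience nor separability is assumed. We determine the bulk in two cases. If $V$ is simple and self-contragredient, we obtain a full conformal field theory with vacuum whose state space is the canonical end. For the non-rigid triplet $\W_{2,3}$ at $c=0$, we prove that the bulk space proposed by Gaberdiel-Runkel-Wood is self-dual and carries correlators in all genera that satisfy the sewing constraints.
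\end{abstract}

\tableofcontents

\section{Introduction and summary}
A vertex operator algebra $V$ describes one chiral half of a two-dimensional conformal field theory. A \emph{full} theory consists of a space of bulk fields, which is a $V\otimes V$-module, and of one conformal block on the double of each world sheet. These \emph{correlators} have to be single-valued and compatible with sewing \cite{Segal,Lewellen}. Whether correlators exist is a basic question, and it is hardest for logarithmic theories. We begin with what is known.

\subsection*{The categorical approach}
For modular fusion categories, correlators are constructed from special symmetric Frobenius algebras in \cite{FRS}, and \cite{FFRS} shows that the boundary fields determine the theory. For non-semisimple modular categories, the sewing constraints are analyzed by Fuchs-Schweigert \cite{FS} and solved for special symmetric Frobenius algebras by Woike \cite{Woike}. All of this needs a rigid tensor product. Beyond rigidity, M\"uller-Woike \cite[Section~9]{MW} obtain correlators \emph{with singularities} from any symmetric Frobenius algebra. There the copairing on the closed sector may be degenerate, each sewing along a circle leaves a puncture, and closed surfaces do not occur.

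\subsection*{The analytic approach}
For rational $V$, Huang-Kong construct full theories in genus zero and one \cite{HK1,HK2}. For $C_2$-cofinite $V$, Gui-Zhang \cite{GZ1,GZ2,GZ3} prove convergence and factorization for \emph{chiral} conformal blocks in all genera. Their results are the analytic input for this paper.

\subsection*{The triplet at $c=0$}
The standard test case beyond rigidity is the triplet $\W_{2,3}$. Gaberdiel-Runkel-Wood find boundary theories for it in \cite{GRW09}. In \cite{GRW11,RGW} they propose a space of bulk fields whose partition function is given by the Cartan matrix. To our knowledge, it has remained open whether these boundary theories extend to a full theory without singularities, and whether the proposed bulk space carries consistent correlators.

\subsection*{The goal of this paper}
We answer both questions affirmatively, the first one for every $C_2$-cofinite vertex operator algebra. A \emph{boundary theory} (Definition~\ref{defboundary}) is a symmetric Frobenius algebra among the $V$-modules, possibly without unit. A world sheet is \emph{admissible} if no component is a sphere with at most one insertion, a torus without insertions, or a disk without bulk insertions and with at most one boundary insertion. Correlators are actual conformal blocks on Riemann surfaces. For $c\neq0$, their identities hold up to the conformal anomaly, as in \cite{Segal}; for $c=0$, they hold exactly.

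\begin{thmA}[The bulk from the boundary]
Let $V$ be an $\mathbb{N}$-graded $C_2$-cofinite vertex operator algebra. Every boundary theory $F\neq0$ extends to an open-closed conformal field theory on all admissible world sheets, with a self-dual bulk space $H_F\neq0$. This extension is the unique reduced one, and $H_F$ is a subquotient of the bulk space of any other extension.
\end{thmA}

Here \emph{reduced} means that disk correlators detect all bulk fields. Next we compute the bulk for the diagonal theory. Denote by $\E=\int_{M}M\otimes M'$ the canonical end of the category of $V$-modules, by $S_i$ the simple modules, by $P_i$ their projective covers, and put
\begin{equation}\label{eqnZ}
Z(\tau)=\sum_{i,j}[P_i:S_j]\,\chi_{S_j}(\tau)\,\chi_{S_i'}(-\bar\tau)\ .
\end{equation}

\begin{thmB}[The diagonal theory]
If $V$ is moreover simple and self-contragredient, then $H_V\cong\E$, and the theory extends to all world sheets. It has a vacuum and the modular invariant partition function \eqref{eqnZ}.
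\end{thmB}

\begin{thmC}[The bulk theory of Gaberdiel-Runkel-Wood]
For $V=\W_{2,3}$, the simple ideal $I\subset V$ is a boundary theory with $H_I\cong\E\cong\E'$. Hence $\E'$ is the bulk space of a conformal field theory at $c=0$ on all admissible world sheets. The theory extends to the torus without insertions, with modular invariant partition function \eqref{eqnZ}.
\end{thmC}

The module $\E'$ is the bulk space of \cite{GRW11}, denoted by $R(\W^*)$ in \cite{RGW}.

\subsection*{The method}
The idea of reconstructing the bulk from the boundary goes back to \cite{FFRS,GR08,RGW}, and in topological field theory to \cite{MS,Costello}. The usual candidate for the bulk is the \emph{full center} of $F$, for which a non-degenerate pairing is hard to obtain. We take instead the \emph{image} of the annulus amplitude, in the spirit of the universal construction of \cite{BHMV}. This is the analogue for $F$ of the image of the Higman map studied in \cite[Section~8]{MW}. It is self-dual by construction, and the sewing constraints for circles can be reduced to those for intervals.

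To compute the image in the diagonal case, we show that the modules annihilated by the radical of the annulus amplitude are essentially a tensor ideal. This is modeled on the argument for the non-degeneracy of modified traces, whose relation to the annulus amplitude was conjectured in \cite{GR19}. It uses the recent rigidity theorem of McRae \cite{McRae}, which builds on \cite{EP}. For $\W_{2,3}$, we apply that theorem to a quotient category. One projective module is invisible in the quotient, and we handle it by a computation with the Eisenstein series $E_2$.

We do not claim that $H_F$ has a vacuum in general. This already fails for the trivial vertex operator algebra (Example~\ref{exhigman}), which is why a few world sheets of low complexity are excluded.

\section{Conformal blocks and world sheets}
Throughout, $V=\bigoplus_{n\ge0}V_n$ is a $C_2$-cofinite vertex operator algebra over $\C$ with central charge $c$. The category $\Mod(V)$ of grading-restricted generalized modules is finite abelian \cite{Huang}. It is a ribbon Grothendieck-Verdier category with right exact tensor product $\boxtimes$, whose duality is the contragredient $M\mapsto M'$ \cite{HLZ,ALSW}. The category $\Mod(V^{\otimes2})$ is its Deligne square, with componentwise tensor product \cite{McRaeD}. The symbol $\otimes$ means $\otimes_\C$.

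\subsection{A reminder on sewing and factorization}
Consider a compact, possibly disconnected Riemann surface with $n$ points and local coordinates, and a module $W\in\Mod(V^{\otimes n})$. A \emph{conformal block} is a linear form on $W$ that satisfies the Ward identities \cite{FBZ,GZ1}. We use the following results.
\begin{enumerate}[label=(B\arabic*),itemsep=2pt]
\item\label{B1} \emph{Propagation} \cite{FBZ,GZ1}. A block extends uniquely to a block with one more point labeled by $V$. We use this tacitly to put a point on every component.
\item\label{B2} \emph{Connection} \cite{GZ2}. Over any family of surfaces with coordinates, the blocks form a vector bundle with a connection. Its dependence on choices and its curvature are scalars, of the form $c$ times a quantity that is independent of $V$ and the modules.
\item\label{B3} \emph{Sewing} \cite{GZ2,GZ3}. Suppose that $r$ points are labeled by $M\in\Mod(V^{\otimes r})$ and $r$ other points by $M'$, and that we can glue the pairs by $\xi\varpi=1$ in their coordinates. Then the contraction of a block over dual bases of $M$ and $M'$ converges absolutely to a block on the glued surface. Several sewings can be performed in any order. Sewing commutes with propagation and sends horizontal families to horizontal families.
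\item\label{B4} \emph{Factorization} \cite{GZ3}. Let $S$ be a sphere with three points. There is a functor $L:\Mod(V)\to\Mod(V^{\otimes2})$, and a block $\kappa^N$ on $S$ with labels $N$ and $L(N)'$, with the following property. For every surface $C$ with two distinguished points and every label $W$ on its other points, sewing with $\kappa^N$ is an isomorphism from the blocks on $C$ with label $W\otimes L(N)$ to the blocks on the glued surface with label $W\otimes N$. Blocks on $S$ with labels $N$ and $A'$ correspond to morphisms $L(N)\to A$.
\item\label{B5} \emph{Genus zero} \cite{HLZ,GZ3}. The blocks on a sphere with labels $M_1,\dots,M_n$ form the space $\Hom(M_1\boxtimes\dots\boxtimes M_n,V')$, and sewing is composition.
\end{enumerate}
The last statement in \ref{B3} can be seen directly. Lift a vector field on the base so that it preserves the coordinates at the sewing points and has poles only at the remaining points. The lift descends to the glued family and defines both connections by the same formula.

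By \cite{GZ4}, $L(V)$ is the end $\E$, and its projection $\pi_M:\E\to M\otimes M'$ corresponds under \ref{B4} to the canonical pairing of $M$ and $M'$. If we write $\Mod(V)$ as the finite-dimensional modules over a basic algebra $B$, then $\Mod(V^{\otimes2})$ is the category of $B$-bimodules and $\E$ corresponds to $B$ \cite{FSS,GZ4}. A submodule $J\subset\E$ is therefore an ideal of $B$. It acts through $\pi_M$ on each module $M$, and we write $JM\subset M$ for the resulting submodule.

\subsection{Passing to topological surfaces}
Let $C$ be a closed oriented smooth surface with finitely many points, each with a tangent ray. The complex structures, together with coordinates whose positive real axes point along the rays, form a contractible space. The subspace on which a given sewing is possible is connected, as one sees by shrinking the coordinate disks. Parallel transport thus identifies all the spaces of blocks with a single space $\Bl(C;W)$. Isotopy classes of diffeomorphisms act on these spaces, and \ref{B1}--\ref{B5} hold for them.

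An element of $\Bl(C;W)$ gives a conformal block for every complex structure, and an identity between sewn elements gives an identity between convergent series. If $c\neq0$, the identifications depend on choices through non-zero factors $e^{cs}$, where $s$ depends only on the geometry. This is the conformal anomaly, and equalities of blocks are understood up to such factors.

\subsection{World sheets}
A \emph{world sheet} is a compact oriented surface $\Sigma$ with finitely many \emph{boundary points} and \emph{interior points}, the latter with tangent rays. Its double is $\widehat\Sigma=\Sigma\cup_{\partial\Sigma}\bar\Sigma$. A boundary point gives one point of $\widehat\Sigma$, whose ray points into $\Sigma$, and is labeled by a $V$-module. An interior point gives two points of $\widehat\Sigma$ and is labeled by a $V^{\otimes2}$-module. We abbreviate $\Bl(\widehat\Sigma;-)$ by $\Bl(\Sigma;-)$.

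\emph{Open sewing} glues small half-disks around two boundary points. \emph{Closed sewing} glues small disks around two interior points. On the double, these are sewings of one and of two pairs of points. We denote by $\D_n$ the disk with $n$ boundary points. The \emph{caps} $K_0$ and $K_1$ are the disks with one interior point and with zero or one boundary point, respectively. Admissible world sheets were defined in the introduction; the caps are admissible.

\begin{definition}\label{defboundary}
A \emph{boundary theory} is a module $F\in\Mod(V)$ with diffeomorphism invariant blocks $\nu_n\in\Bl(\D_n;F^{\otimes n})$ for $n\ge2$ such that $\nu_2$ is a non-degenerate form and the open sewing of $\nu_m$ and $\nu_n$ is $\nu_{m+n-2}$. For the sewing, $F'$ is identified with $F$ through $\nu_2$. The theory is \emph{unital} if the same holds with $n\ge0$.
\end{definition}

By \ref{B5}, a symmetric Frobenius algebra in $\Mod(V)$ in the sense of \cite[Section~9]{MW} is a unital boundary theory, with $\nu_n$ its operation of total arity $n$. For $\W_{2,3}$, these algebras are the boundary theories of \cite{GRW09,RGW}, with the symmetry condition added in \cite{MW}.

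\begin{definition}\label{defcft}
An \emph{open-closed conformal field theory} extending $F$ consists of a module $H\in\Mod(V^{\otimes2})$ and blocks $\Lambda_\Sigma\in\Bl(\Sigma;F^{\otimes m}\otimes H^{\otimes n})$ for all admissible $\Sigma$ with $m$ boundary and $n$ interior points, such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item The $\Lambda_\Sigma$ are invariant under diffeomorphisms and multiplicative under disjoint unions.
\item $\Lambda_{\D_n}=\nu_n$, and the correlator of the sphere with two interior points is a non-degenerate form on $H$.
\item If an admissible $\Sigma^\natural$ arises from $\Sigma$ by an open or a closed sewing, then $\Lambda_{\Sigma^\natural}$ is the sewing of $\Lambda_\Sigma$, formed with the two forms in (ii).
\end{enumerate}
The theory is \emph{reduced} if no non-zero submodule of $H$ is annihilated by both $\Lambda_{K_0}$ and $\Lambda_{K_1}$.
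\end{definition}

\section{The bulk from the boundary}
We fix a boundary theory $F$.

\subsection{Open correlators}
The first step is the familiar construction of an open theory from ribbon graphs \cite{Costello,MW}, carried out for analytic blocks.

\begin{proposition}\label{propopen}
Consider the admissible world sheets that have no interior points and no closed components. On these, there are unique blocks $\Lambda_\Sigma$ that extend the $\nu_n$, satisfy (i), and are compatible with open sewing.
\end{proposition}

\begin{proof}
Call a system of disjoint arcs in $\Sigma$ a \emph{cut system} if cutting along it leaves disks $\D_n$ with $n\ge2$. Each cut system defines a block by sewing the $\nu_n$. This block does not change when we pass to a larger cut system: by \ref{B3} we may sew along the new arcs first, and this reproduces the $\nu_n$ of the old pieces.

Any two cut systems are related by isotopies and by adding or removing arcs. Indeed, after removing the arcs that only produce pieces $\D_2$, this is the connectedness of the complex of ribbon graph spines \cite{Harer,Hatcher}. The disk $\D_2$ and the annulus without points have only one minimal cut system. Hence the block is independent of the cut system.

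Diffeomorphisms permute cut systems, which gives invariance. Adding the arc along which we sew to a cut system of $\Sigma$ gives a cut system of $\Sigma^\natural$, which gives compatibility with open sewing. Uniqueness is clear.
\end{proof}

\subsection{Caps and the Higman form}
The double of $K_1$ is the sphere $S$ in \ref{B4}, and $K_0$ is $K_1$ with label $V$ by \ref{B1}. We put
\[
L:=L(F)\oplus L(V)
\]
and regard $\kappa^F$ and $\kappa^V$ as blocks $\kappa_1\in\Bl(K_1;F\otimes L')$ and $\kappa_0\in\Bl(K_0;L')$. Sewing a cap to an interior point $z$ of $\Sigma$ replaces $z$ by a boundary circle; we denote the result by $\Sigma\#_zK_i$. By \ref{B4}, sewing with $\kappa_1$ and $\kappa_0$ is an isomorphism
\begin{equation}\label{eqncap}
\Bl(\Sigma;W\otimes L)\xrightarrow{\ \cong\ }\Bl(\Sigma\#_zK_1;W\otimes F)\oplus\Bl(\Sigma\#_zK_0;W)
\end{equation}
for every label $W$ of the other points. We call this \emph{capping}.

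Let $\Sigma$ be admissible, and assume that each component has a boundary or an interior point. Capping all interior points in any way gives a world sheet covered by Proposition~\ref{propopen}. By \eqref{eqncap}, there is a unique block
\[
\tL_\Sigma\in\Bl(\Sigma;F^{\otimes m}\otimes L^{\otimes n})
\]
whose cappings are these open correlators. One cut system serves for all choices of caps, so that the anomaly factors agree for all summands. By uniqueness, the $\tL_\Sigma$ satisfy (i) and are compatible with open sewing, and capping $z$ by $\kappa_i$ turns $\tL_\Sigma$ into $\tL_{\Sigma\#_zK_i}$.

\begin{definition}
The \emph{Higman form} $t$ of $F$ is the block $\tL$ of the sphere with two interior points. It is a symmetric invariant bilinear form on $L$. We denote by $t^\flat:L\to L'$ the associated morphism and put
\[
H_F:=L/\ker t^\flat\ .
\]
\end{definition}

The form $t$ is non-degenerate on $H_F$. Since a cap is a capped two-point sphere, we have
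\begin{equation}\label{eqntkappa}
\tL_{K_i}=\kappa_i\circ t^\flat\qquad\text{for }i=0,1\ .
\end{equation}

\begin{example}\label{exhigman}
Let $V=\C$, and let $F$ be a symmetric Frobenius algebra. On $L(F)=F$, the form is $t(a,b)=\tr(x\mapsto axb)$, and $H_F$ is the Higman ideal of $F$. For $F=\C[x]/(x^2)$, this ideal is spanned by $x$. Its product is zero, so it has no unit.
\end{example}

\subsection{Sewing along circles}
The following lemma converts a closed sewing into a capping followed by an open sewing.

\begin{lemma}\label{lemmakey}
Let $z$ be an interior point on a component of $\Sigma$ with non-empty boundary. There is a block $\kappa_{\Sigma,z}$ on $\Sigma$, with $z$ labeled by $L'$ and the other interior points by $L$, such that:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\tL_\Sigma$ is $\kappa_{\Sigma,z}$ precomposed with $t^\flat$ at $z$.
\item For every other interior point $y$, sewing $\kappa_{\Sigma,z}$ at $y$ and $z$ with the canonical pairing of $L$ and $L'$ gives $\tL_{\Sigma^\natural}$.
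\end{enumerate}
\end{lemma}

\begin{proof}
If the component of $z$ is $K_0$, take the product of $\kappa_0$ with the block $\tL$ of the remaining components. Then (a) is \eqref{eqntkappa}, and (b) is capping.

Otherwise, choose an arc from $z$ to the boundary. A neighborhood of this arc is a cap $K_1$. Hence $\Sigma$ is an open sewing of $\Sigma'\sqcup K_1$, where $\Sigma'$ is admissible and has a new boundary point in place of $z$. Let $\kappa_{\Sigma,z}$ be the open sewing of $\tL_{\Sigma'}\otimes\kappa_1$. Then (a) follows from \eqref{eqntkappa} and the compatibility with open sewing.

For (b), exchange the two sewings by \ref{B3}. The closed sewing now comes first. It is a capping and gives $\tL_{\Sigma'\#_yK_1}$. The open sewing turns this block into $\tL_{\Sigma^\natural}$.
\end{proof}

We say that $\tL_\Sigma$ \emph{descends at $z$} if it vanishes whenever its argument at $z$ lies in $\ker t^\flat$. This depends only on the component of $z$.

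\begin{proposition}\label{propsewing}
The block $\tL_\Sigma$ descends at every interior point. Let $\Sigma^\natural$ be a closed sewing of $\Sigma$ at $y$ and $z$ such that the new component has a boundary or an interior point. Then $\tL_{\Sigma^\natural}$ is the sewing of $\tL_\Sigma$ over $H_F$.
\end{proposition}

\begin{proof}
\emph{Step 1.} If the component of $z$ has a boundary, descent follows from Lemma~\ref{lemmakey}~(a). If it is closed and has a second interior point, we cap that point. Both cappings descend at $z$, and hence so does $\tL_\Sigma$, by \eqref{eqncap} with the label $\ker t^\flat$ at $z$.

\emph{Step 2.} We prove the sewing formula under the assumption that $\tL_\Sigma$ descends at $y$ and $z$. After exchanging $y$ and $z$ if necessary, the component of $z$ has a boundary or an interior point other than $y$ and $z$. By \eqref{eqncap}, we may cap such a point. So we can assume that this component has a boundary.

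The block $\kappa_{\Sigma,z}$ descends at $y$. Indeed, in its construction $y$ belongs to a block $\tL$ on a component that either has a boundary or is an unchanged component of $\Sigma$. In each generalized weight space of $L$, choose a basis that consists of a basis of $\ker t^\flat$ and further vectors $l_\alpha$. In the sum of Lemma~\ref{lemmakey}~(b), only the $l_\alpha$ contribute at $y$. Their dual vectors are $t^\flat l^\alpha$, where the $l^\alpha$ represent the $t$-dual basis of $H_F$. By Lemma~\ref{lemmakey}~(a), this sum is therefore, term by term, the sewing of $\tL_\Sigma$ over $H_F$.

\emph{Step 3.} It remains to prove descent if $z$ is the only point on a closed component. By admissibility, this component has genus $g\ge1$. It is a closed sewing of a surface of genus $g-1$ with three points, one of which is $z$. Step~1 applies to these three points. By Step~2, our block is a sewing of a block that descends at $z$.
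\end{proof}

\begin{theorem}\label{thmmain}
Every boundary theory $F\neq0$ extends to an open-closed conformal field theory with bulk space $H_F\neq0$. This extension is the unique reduced one, and $H_F$ is a subquotient of the bulk space of any other extension.
\end{theorem}

\begin{proof}
\emph{Existence.} By Proposition~\ref{propsewing}, the $\tL_\Sigma$ descend to blocks $\Lambda_\Sigma$ with labels $H_F$, and these satisfy Definition~\ref{defcft}. Only closed components without points are missing. Let $\Sigma$ be such a connected surface; its genus is at least two. Cutting along an essential simple closed curve $\gamma$ gives an admissible world sheet, and we let $\Lambda_\Sigma^\gamma$ be the sewing of its correlator.

If $\gamma$ and $\gamma'$ are disjoint and not isotopic, cut along both. By Proposition~\ref{propsewing}, sewing in the two possible orders gives $\Lambda_\Sigma^\gamma$ and $\Lambda_\Sigma^{\gamma'}$, so these agree by \ref{B3}. The curve complex of $\Sigma$ is connected \cite[Chapter~4]{FM}. Hence $\Lambda_\Sigma^\gamma$ is independent of $\gamma$, which gives both invariance and the missing sewing constraints.

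Capping $t$ twice with $\kappa_0$ gives the correlator of the annulus without points. Its value on the vacuum is the character $\chi_F\neq0$, so $H_F\neq0$. By \eqref{eqntkappa} and \ref{B4}, the cap correlators correspond to the embedding $H_F\to L'$ induced by $t^\flat$. Thus the theory is reduced.

\emph{Uniqueness.} Let $(H,\Lambda^1)$ be any extension, and let $t_1$ be its form on $H$. Its open correlators are those of Proposition~\ref{propopen}. By \ref{B4}, its cap correlators define a morphism $b:L\to H'\cong H$. The sewing constraint for caps says that $\Lambda^1_\Sigma\circ b^{\otimes n}$ has the same cappings as $\tL_\Sigma$, so these blocks agree. In particular, $t=t_1\circ(b\otimes b)$, and $H_F$ is a quotient of $b(L)$.

The extension is reduced exactly if the transpose of $b$ is injective, that is, if $b$ is surjective. In that case $\ker b=\ker t^\flat$, and $b$ induces an isomorphism $H_F\cong H$ that identifies the correlators.
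\end{proof}

\begin{corollary}
Every boundary theory of Gaberdiel-Runkel-Wood for $\W_{2,3}$, in the sense of \cite[Section~9]{MW}, extends to an open-closed conformal field theory without singularities.\qed
\end{corollary}

\subsection{The vacuum}
Suppose that $F$ is unital. Then Proposition~\ref{propopen} extends to $\D_0$ and $\D_1$, because cutting off a piece $\D_1$ does not change a correlator. Hence $\tL$ is also defined on the sphere with one interior point.

\begin{proposition}\label{propvacuum}
If $F$ is unital and $\tL$ descends on the one-point sphere, then the theory extends to all world sheets.
\end{proposition}

\begin{proof}
The assumption supplies the only case of descent that Proposition~\ref{propsewing} does not cover. The proofs above then apply whenever each component has a boundary or an interior point. In particular, sewing a one-point sphere to an interior point removes this point, if the component has a boundary or another point. This is the \emph{vacuum}.

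For a closed connected $\Sigma$ without points, define $\Lambda_\Sigma$ by inserting the vacuum into the one-point correlator of $\Sigma$. This is invariant. If $\Sigma$ is the result of a closed sewing, we may insert the vacuum before sewing without changing the correlator. Exchanging the two sewings proves the constraint.
\end{proof}

\section{The diagonal theory}\label{secdiag}
In this section, we treat two cases simultaneously:
\begin{enumerate}[label=(\Roman*),itemsep=0pt]
\item $V$ is simple and self-contragredient, and $I=V$.
\item $V=\W_{2,3}$, and $I$ is the ideal generated by the conformal vector.
\end{enumerate}
In case (II), $V$ is $C_2$-cofinite with $c=0$, the module $I$ is simple and self-contragredient with one-dimensional lowest weight space of weight two, and $V/I\cong\C$ \cite{AM10,GRW09}. In both cases, $I$ has a non-degenerate symmetric invariant form $(-,-)$. We denote by $\iota:V'\to I'\cong I$ the resulting surjection.

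Let $\N\subset\Mod(V)$ consist of the modules on which $I$ acts by zero. In case (I), $\N=0$. In case (II), $\N$ consists of the modules concentrated in weight zero, because all Virasoro modes vanish on such a module. In both cases, $\N$ is a Serre subcategory that is closed under contragredients.

\subsection{The boundary theory of an ideal}
Let $\nu_n$ be the block obtained by propagating $(-,-)$ to $n-2$ further points and restricting to $I$. In standard coordinates, it is
\[
\bigl(f_1,Y(f_2,x_2)\cdots Y(f_n,x_n)\mathbf{1}\bigr)\ .
\]
It is symmetric in $f_2,\dots,f_n$ by locality, and the symmetry of the form exchanges the roles of $f_1$ and $f_n$. So it does not depend on the two points from which we start. Inserting dual bases of $I$ between two vertex operators gives the sewing relation. Thus $I$ is a boundary theory, and it is unital in case (I).

In this theory, an additional boundary point labeled by $I$ is the restriction of a propagated point. This holds on disks by definition, and then in general by \ref{B3}. Therefore all $\tL_\Sigma$ factor through the morphism $L=L(I)\oplus\E\to\E$ induced by $I\subset V$. We replace $L$ by $\E$, so that $\kappa_1$ is the propagation of $\kappa_0$, restricted to $I$. Then
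\[
H_I=\E/J\ ,\qquad J:=\ker\bigl(t^\flat:\E\to\E'\bigr)\ .
\]
Our aim is to show that $J=0$.

\subsection{A rigid quotient}
Denote by $[X,M]=(X\boxtimes M')'$ the internal hom, and by
\[
e_X:X\boxtimes X'\longrightarrow V'\xrightarrow{\ \iota\ }I\subset V
\]
the evaluation followed by $\iota$. We use the following result \cite[Corollary~1.2]{McRae}: \emph{a locally finite abelian pivotal braided r-category with simple unit and finitely many simple objects is rigid, with duals given by its duality functor.} Here an r-category is a Grothendieck-Verdier category whose unit is dualizing.

\begin{lemma}\label{lemmarigid}
The morphism $a:X'\boxtimes M\to[X,M]$ adjoint to $e_X\boxtimes\mathrm{id}_M$ has its kernel in $\N$.
\end{lemma}

\begin{proof}
Let $\Q=\Mod(V)/\N$ be the Serre quotient, and write $\rho_A:I^{\boxtimes n}\boxtimes A\to A$ for the action. We claim that a morphism $s:A\to A_1$ has kernel and cokernel in $\N$ if and only if, for some $n$, there is a morphism $g:I^{\boxtimes n}\boxtimes A_1\to A$ with $sg=\rho_{A_1}$ and $g(\mathrm{id}\boxtimes s)=\rho_A$.

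If $g$ exists, then $I$ annihilates the kernel and the cokernel, since $I\cdot I=I$. Conversely, the action $I\boxtimes A_1\to A_1$ lands in the image of $s$. The action $I\boxtimes A\to A$ factors through $I\boxtimes\operatorname{im}s$ by right exactness. The composite of these two maps is the required $g$, with $n=2$.

The criterion is stable under $\boxtimes$, so $\Q$ inherits a balanced braided structure. It also shows that the maps $\rho_A$ are invertible in $\Q$ and cofinal among such maps to $A$. Hence
\[
\Hom_\Q(A,M)=\colim_n\Hom(I^{\boxtimes n}\boxtimes A,M)\ ,
\]
and $[X,M]$ is still the internal hom in $\Q$. The morphism $V'\to V$ given by $\iota$ is invertible in $\Q$, and $V\cong I$ is simple in $\Q$. So $\Q$ is a finite r-category with simple unit and evaluations $e_X$, and its balancing makes it pivotal. By McRae's theorem, $\Q$ is rigid. Therefore $a$ is invertible in $\Q$.
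\end{proof}

\subsection{Moving a bulk field across the annulus}
For a module $X$, let $p_X\in\Bl(K_1;I\otimes(X\otimes X'))$ be the propagation of the canonical pairing of $X$ and $X'$, restricted to $I$. Open sewing of $p_X$ to a boundary point inserts the morphism $e_X$ at that point.

\begin{lemma}\label{lemmaideal}
Let $M$ be a module with $JM=0$. For every module $X$, the module $N=X'\boxtimes M$ satisfies $JN\in\N$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $A$ be an annulus with an interior point $z$ labeled by $X\otimes X'$. We obtain two blocks on $A$ by sewing $p_X$ to the annulus correlator with one boundary point, on the first or on the second boundary circle. These blocks agree. To see this, cut $A$ along an arc from one circle to the other that avoids $z$. The result is a disk with two boundary points and the point $z$. On this disk, both blocks are the propagation of the canonical pairing of $X$ and $X'$ to the two boundary points.

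\emph{Step 2.} The open sewing of $p_X$ and $\kappa_1$ is a block on a disk with two interior points, labeled by $X\otimes X'$ and $\E'$. By \ref{B4}, it is the capping by $\kappa_0$ of a unique block on a sphere with three interior points. By \ref{B5}, the latter is a morphism
\[
m_X:(X\otimes X')\boxtimes\E\longrightarrow\E\ .
\]
View $A$ as a sphere with points $z,y_1,y_2$ that is capped at $y_1$ and $y_2$. The two blocks in Step~1 are the cappings of $t$ composed with $m_X$ at $y_1$ and at $y_2$, respectively. Since capping is injective, these two composites agree. The second one vanishes if the argument at $y_1$ lies in $J$, and hence so does the first. This means that $m_X$ maps $(X\otimes X')\boxtimes J$ into $J$.

\emph{Step 3.} Put $\alpha=e_X\boxtimes\mathrm{id}_M:X\boxtimes N\to M$, and let $\alpha':X'\boxtimes N'\to M'$ be the morphism corresponding to the identity of $N$. We claim that
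\begin{equation}\label{eqnpim}
\pi_M\circ m_X=(\alpha\otimes\alpha')\circ(\mathrm{id}\boxtimes\pi_N)\ .
\end{equation}
It suffices to compare both sides after capping the input $\E$. We then obtain blocks on a sphere with the labels $M',X,X',M$, whose equator separates the first two from the last two. The left-hand side gives the insertion of $e_X$ into the canonical pairing of $M'$ and $M$. The right-hand side gives the sewing of $\alpha$ and $\alpha'$ over $N$ along the equator. By \ref{B5}, both are $e_X\boxtimes\mathrm{id}_M:X\boxtimes X'\boxtimes M\to M$.

\emph{Step 4.} We have $\pi_M(J)=0$ by assumption. By Step~2 and \eqref{eqnpim}, $\alpha\otimes\alpha'$ vanishes on $(X\otimes X')\boxtimes\pi_N(J)$. The adjoint of $\alpha'$ is the isomorphism $N'\cong[X',M']$, and the adjoint of $\alpha$ is the morphism $a$ of Lemma~\ref{lemmarigid}. Therefore $\pi_N(J)\subset\ker a\otimes N'$, which says that $JN\subset\ker a\in\N$.
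\end{proof}

\begin{proposition}\label{propJP}
If $S_i\notin\N$, then $JP_i\in\N$.
\end{proposition}

\begin{proof}
There is a simple module $M\notin\N$ with $JM=0$. Otherwise, $\E/J$ would be zero in case (I) and concentrated in weight zero in case (II). The annulus correlator $\chi_I(-1/\tau)$, computed by closed sewing over $\E/J$, would then be zero or a polynomial in $\tau$. This is impossible, because $\chi_I$ is non-zero, and in case (II) it is periodic and not constant.

Since $I$ is simple and acts non-trivially on $M$, the evaluation $M'\boxtimes M\to I$ is surjective. The action $P_i\boxtimes I\to P_i$ is surjective as well, because it is non-zero on the top $S_i$. For $X'=P_i\boxtimes M'$, the module $N=X'\boxtimes M$ thus surjects onto $P_i$. Hence $JP_i$ is a quotient of $JN$, which lies in $\N$ by Lemma~\ref{lemmaideal}.
\end{proof}

\begin{theorem}\label{thmdiag}
If $V$ is simple and self-contragredient, then $H_V\cong\E$, and the theory extends to all world sheets. It has a vacuum and the modular invariant partition function \eqref{eqnZ}.
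\end{theorem}

\begin{proof}
Here $\N=0$, so $JP_i=0$ for all $i$ by Proposition~\ref{propJP}. Hence $J=0$. The block of the one-point sphere factors through $\E$ and therefore descends, so Proposition~\ref{propvacuum} applies.

The torus correlator is the trace over $\E$. Since $S_j\otimes S_i'$ has multiplicity $[P_i:S_j]$ in $\E$, this trace is \eqref{eqnZ}. With the usual factors $q^{-c/24}$, the connection in genus one is flat and $\mathrm{SL}_2(\Z)$-equivariant \cite{Zhu}. The anomaly therefore reduces to a character of $\mathrm{SL}_2(\Z)$. This character is trivial on the Dehn twist about the sewing curve, and hence trivial.
\end{proof}

\section{The bulk theory of the triplet $\W_{2,3}$ at $c=0$}
We now specialize to case (II) of Section~\ref{secdiag}.

\subsection{A reminder on the representation theory}
Let $S_0=V/I$ be the trivial module. We use the following facts.
\begin{enumerate}[label=(W\arabic*),itemsep=2pt]
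\item\label{W1} The module $S_0$ is the only simple module that has a non-zero vector of weight zero \cite{AM10}.
\item\label{W2} Each $P_i$ has simple socle $S_i$, and $[P_0:S_0]=3$ \cite{Nakano}.
\item\label{W3} With $q=e^{2\pi\mathrm{i}\tau}$, the character of $I$ is \cite{FGST,GRW09}
\[
\chi_I(\tau)=\frac1{\eta(\tau)}\sum_{k\in\Z}k^2\Bigl(q^{(12k+5)^2/24}-q^{(12k+1)^2/24}\Bigr)\ .
\]
\end{enumerate}

\subsection{Non-degeneracy in weight zero}
By \ref{W1}, the generalized weight zero space of a module $M$ is $\Hom(P_0,M)$. The part of $\E$ of weight $(0,0)$ is therefore $e_0Be_0$, where $e_0$ is the idempotent of $P_0$. By \ref{W2}, this is a local algebra of dimension three. Let $x\in e_0Be_0$ be the nilpotent element given by the action of $L_0$.

\begin{lemma}\label{lemmaE2}
We have $t(x^2,e_0)\neq0$. Consequently, $e_0Je_0=0$.
\end{lemma}

\begin{proof}
The double of the annulus $\{r\le|w|\le1\}$ is the torus with $q=r^2$. We evaluate its correlator on the vacuum in two ways. Open sewing gives $\chi_I(-1/\tau)$. Closed sewing contracts $t$ with two copies of $\kappa_0$ and one propagator $r^{L_0+\bar L_0}$. Since $\kappa_0$ induces the canonical pairing on every module, it is the sum of the projections onto all generalized weight spaces, and its component of weight $(0,0)$ is $e_0$. The coefficient of $q^0$ in the expansion of $\chi_I(-1/\tau)$ is therefore the polynomial
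\begin{equation}\label{eqnq0}
t\bigl(e^{2\pi\mathrm{i}\tau x},e_0\bigr)\ .
\end{equation}

In \ref{W3}, substitute $n=12k+n_0$ with $n_0\in\{1,5\}$, so that $144k^2=n^2-2n_0n+n_0^2$. By Euler's identity,
\[
\eta=\sum_{n\equiv1\,(12)}q^{n^2/24}-\sum_{n\equiv5\,(12)}q^{n^2/24}\ .
\]
The terms with $n^2$ thus add up to $-\frac{24}{144}\,q\partial_q\log\eta=-\frac1{144}E_2$. The other terms are theta series of weight $3/2$ and $1/2$ divided by $\eta$. Under $\tau\mapsto-1/\tau$, they become $q$-series multiplied by $\tau$ and by $1$, respectively. Since $E_2(-1/\tau)=\tau^2E_2(\tau)+\frac{6\tau}{\pi\mathrm{i}}$, the coefficient of $\tau^2q^0$ in $\chi_I(-1/\tau)$ is $-1/144$. Comparison with \eqref{eqnq0} gives
\[
t(x^2,e_0)=\frac1{288\pi^2}\ .
\]
In particular, $x^2\neq0$, and so $e_0Be_0=\C[x]/(x^3)$. Every non-zero ideal of this algebra contains $x^2$, whereas $x^2\notin J$.
\end{proof}

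\subsection{The main result for the triplet}
It remains to combine the two non-degeneracy statements and to treat the torus, for which no vacuum is available to us.

\begin{theorem}\label{thmtriplet}
For $V=\W_{2,3}$, the boundary theory $I$ has the bulk space $H_I\cong\E\cong\E'$. Hence $\E'$ is the bulk space of a conformal field theory at $c=0$ on all admissible world sheets. The theory extends to the torus without insertions, with modular invariant partition function \eqref{eqnZ}.
\end{theorem}

\begin{proof}
For $i\neq0$, the submodule $JP_i\subset P_i$ lies in $\N$ by Proposition~\ref{propJP}. The socle of $P_i$ is not in $\N$ by \ref{W2}, so $JP_i=0$. If $JP_0$ were non-zero, it would contain the socle $S_0$ of $P_0$, and then $e_0Je_0\neq0$. This contradicts Lemma~\ref{lemmaE2}. Hence $J=0$, and $t^\flat:\E\to\E'$ is an isomorphism because both modules have the same length. Theorem~\ref{thmmain} provides the correlators.

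Let $T$ be the torus without points. For an essential simple closed curve $\gamma$, let $Z_\gamma\in\Bl(T)$ be the closed sewing of $t$ along $\gamma$. We have to show that $Z_\gamma$ is independent of $\gamma$.

Let $j:V'\otimes V\to\E'\cong H_I$ be the transpose of $\pi_V$. By \eqref{eqntkappa}, the cap correlator $\Lambda_{K_1}$ precomposed with $j$ is $p_{V'}$. For $f\in I$, $k\in V'$ and $v\in V$, we have
\[
\langle k,Y(f,w)v\rangle=\bigl(\iota k,Y(f,w)v\bigr)\ .
\]
So $p_{V'}$ is the propagation of $\nu_2$, precomposed with $\iota$. On an annulus, inserting the bulk field $j(k\otimes v)$ therefore amounts to propagating the annulus correlator to $\iota k\otimes v\in V\otimes V$. By injectivity of capping, the three-point correlator of the sphere with the insertion $j(k\otimes v)$ is the propagation of $t$ to $\iota k\otimes v$.

Now sew the two remaining points. We find that the propagation of $Z_\gamma$ to $\iota k\otimes v$ is the one-point correlator of the torus evaluated on $j(k\otimes v)$. It is thus independent of $\gamma$. The same argument applies with the two tensor factors exchanged. Therefore any difference $Z_\gamma-Z_{\gamma'}$, propagated to an interior point, vanishes on $I\otimes V+V\otimes I$.

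Such a difference is a multiple of the block given by $V\otimes V\to S_0\otimes S_0=\C$. This block is invariant under the mapping class group. Hence $g\mapsto g.Z_\gamma-Z_\gamma$ is a homomorphism $\mathrm{SL}_2(\Z)\to\C$. It vanishes because $\mathrm{SL}_2(\Z)$ has finite abelianization. The group acts transitively on the curves $\gamma$, so $Z_\gamma$ is independent of $\gamma$. Its value on the vacuum is the trace over $\E$, which is \eqref{eqnZ}.
\end{proof}

The theory is logarithmic: by Lemma~\ref{lemmaE2}, $L_0$ has a Jordan block of size three on its bulk fields of weight $(0,0)$.

\begin{question}
For which unital boundary theories does $H_F$ have a vacuum? For $V=\C$, the Higman ideal contains the unit exactly if $F$ is semisimple, while Theorem~\ref{thmdiag} gives examples with a vacuum in non-semisimple categories.
\end{question}

\end{document}
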